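# Online metric matching below $\log^2 n$ via onion layerings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm for online minimum-cost bipartite matching that is $O((\log n\log\log n)^{3/2})$-competitive on every metric with $n$ servers. This improves the $O(\log^2 n)$ bound that Bansal, Buchbinder, Gupta and Naor proved in 2007. The same guarantee holds for online transportation with $n$ sites of arbitrary capacities.

The algorithm has two main ingredients. The first is a priced random partition, which we call an *onion layering* after the onion partitions of Chawla, Filtser, Sheridan and Trachtenberg. The second is a stability theorem for minimum-cost matchings whose costs are perturbed by such layerings. A merge step combines them so that the loss from separating points and the loss from routing between cells are added rather than multiplied.

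## 1 Introduction

In online metric matching, $n$ servers occupy known points of a metric space. Requests arrive one at a time, and each must be assigned immediately and permanently to an unused server. The cost is the total length of the assignments. The optimal deterministic competitive ratio is $2n-1$ [KP93, KMV94]. Meyerson, Nanavati and Poplawski [MNP06] obtained a randomized ratio of $O(\log^3 n)$, and Bansal et al. [BBGN14] improved it to $O(\log^2 n)$. The uniform metric gives a lower bound of $\Omega(\log n)$.

The bound of [BBGN14] is a product. One logarithm pays for embedding the metric into a hierarchically separated tree (HST) [FRT04], and the other pays for matching online on that tree. Each factor is tight on its own. To our knowledge, it has remained open whether any algorithm is $o(\log^2 n)$-competitive on general metrics.

**We answer this question by improving the exponent of the logarithm.**

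**Theorem 1.1 (Online metric matching).** *There is a randomized algorithm for online metric matching that is $O((\log n\log\log n)^{3/2})$-competitive against an oblivious adversary on every metric with $n$ servers.*

We do not reach the lower bound. Whether $O(\log n)$ is achievable remains open.

**Technical contribution: partitions with prices.** Chawla et al. [CFST26] face a similar product when they extend an HST embedding to new points. They arrange each cluster as a shell around an anchor, with diameter bounded in terms of the shell's radius. A pair is separated with probability inversely proportional to that radius, and then pays an amount proportional to it. The radius cancels, and the distortion inside a cluster never multiplies the separation probability. The embeddings of the clusters are then merged.

We share the aim of keeping two losses from multiplying. Our cells are unions of shells around anchors. A request pays a toll for each shell that it crosses outward and receives a refund for each shell that it crosses inward. A move out of a cell is charged $O(\log n)$ times the cell's radius, whatever algorithm runs inside the cell. Since the radius again cancels, we can let it vary randomly over about $W$ distance scales. This lowers the separation parameter by a factor of $W$.

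**Stable guides.** The cells are now much smaller than the cluster containing them, so we cannot afford to charge a move between cells the diameter of the cluster. We route these moves using a *guide*, which maintains a minimum-cost matching under the tolls. Its analysis rests on one identity. The derivative of a request's marginal cost with respect to the height of its anchor is the indicator that the augmenting path ends outside the anchor's cell. Marginal costs are nonnegative and sum to the final optimum, so such exits are rare.

**Balancing the two losses.** Up to powers of $\log\log n$, separations cost $(\log^2 n)/W$ times the optimum, and the guides cost $W\log n$ times the optimum. These losses add, and we take $W$ close to $\sqrt{\log n}$.

### 1.1 Related work

Better bounds are known in restricted settings. Gupta and Lewi [GL12] obtain $O(\log n)$ for metrics of constant doubling dimension. On the line, Raghavendra [Rag18] obtains $O(\log n)$ deterministically, and Peserico and Scquizzato [PS21] prove a lower bound of $\Omega(\sqrt{\log n})$. Random arrival order and independent requests are treated in [Rag16] and [GGPW19]. For online transportation, Kalyanasundaram, Pruhs and Stein [KPS23] obtain $O(\log^2 n)$, where $n$ counts sites.

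Several of our tools have earlier sources:

- The guide is the permutation algorithm of [KP93, KMV94], run on perturbed costs.
- Stabilizing an optimizer with exponential noise is the principle of following the perturbed leader [KV05]. Dorkofikis et al. [DHP+26] use memoryless perturbations in a related way for shortest path trees.
- Our cells are randomly shifted Voronoi cells, as in Miller, Peng and Xu [MPX13].
- Telescoping local growth rates comes from the analysis in [FRT04] of the partitions of [CKR05]. Gaining from a random scale appears in [FHRT03]. Our nested mass thresholds resemble Seymour's region growing [Sey95].
- Reassignments and random choices among free servers are used in [MNP06, BBGN14].

From [CFST26] we take the aim of keeping two losses from multiplying. We do not use its theorems as black boxes.

## 2 Definitions and results

#### Online matching

Let $S$ be a set of $n$ distinct points with metric $d$, each holding one server. Section 7 covers coincident servers. The adversary fixes the requests in advance, and $\mathrm{OPT}$ denotes the optimal offline cost. An algorithm is $\alpha$-competitive if its expected cost is at most $\alpha\cdot\mathrm{OPT}$.

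We make two standard reductions. First, every request is located at a point of $S$. Moving each request to its nearest server displaces the requests by at most $\mathrm{OPT}$ in total, so this changes $\alpha$ to at most $2\alpha+1$. Second, there are as many requests as servers, since we can append requests at the servers that the optimum leaves unused.

Fix an optimal matching $M^*$. For $P\subseteq S$, let $b(P)$ count the edges of $M^*$ with exactly one end in $P$. A *local algorithm* for $P$ sees only the requests located in $P$. It serves the first $|P|$ of them with servers of $P$ and ignores the rest.

#### Clusters

Set
$$m=\lceil\log_2\ln n\rceil,\qquad W=\sqrt{\ln n/m^3},\qquad A=e^{3W}.$$
We use $n$ only as an upper bound on $|S|$, so we may assume that it exceeds a large constant. In particular, $W\ge3$ and $A^{2m}\le n$.

A *cluster* is a pair $(P,R)$ with $P\subseteq S$ and $\operatorname{diam}(P)\le R$. The following notation is relative to a cluster. Put $\sigma_i=RA^{-m-i}$ for $0\le i\le m$. Let $\delta$ be the shortest path pseudometric on $P$ obtained by replacing every distance below $R/n^3$ with zero. Then
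$$\delta\le d\le\delta+R/n^2\le\delta+\sigma_m. \tag{1}$$

Let $B(v,x)$ be the closed $\delta$-ball in $P$, and let $N(v,x)=|B(v,x)|$. Define
$$\Lambda(v)=W+\ln\frac{|P|}{N(v,\sigma_m/4)},\qquad \rho(u,v)=\frac{\Lambda(u)+\Lambda(v)}{W}\,\delta(u,v).$$
For the analysis, we also define
$$a(P)=\sum_{(u,v)\in M^*:\ u,v\in P}\rho(u,v),\qquad \Phi(P)=6a(P)+R\,b(P).$$

#### Layerings

**Definition 2.1 (Layering).** A *layering* of $P$ consists of finitely many anchors $c$. Each has a fixed function $\psi_c:P\to\mathbb R$ and an independent random *height* $\xi_c$ ranging over a closed bounded interval. The *depth* of $v$ is
$$F(v)=\max\Big\{0,\ \max_c\big(\xi_c-\psi_c(v)\big)\Big\}.$$
The *cell* $K_c$ consists of the points of positive depth at which $c$ attains the maximum. Ties are broken by a fixed order.

**Definition 2.2 (Priced moves).** Suppose finitely many independent layerings are given. A *priced move* is a triple $(r,z,g)$, where $r\in P$ is fixed, and $z\in P$ and $g\ge0$ are measurable functions of the heights. For every anchor $c$ and all values of the other heights, $g$ must be Lipschitz in $\xi_c$, with
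$$\frac{\partial g}{\partial\xi_c}=\mathbf 1[r\in K_c]-\mathbf 1[z\in K_c]\quad\text{almost everywhere}. \tag{2}$$
A family $(r_t,z_t,g_t)$ of priced moves has *budget* $\Phi$ if $\sum_tg_t\le\Phi$ for all values of the heights.

#### Main results

Theorem 1.1 asserts the existence of a good local algorithm for $S$. We also prove the following extension.

**Corollary 2.3 (Online transportation).** *The bound of Theorem 1.1 holds when each of $n$ sites holds an arbitrary number of servers.*

## 3 Components of the algorithm

To build a local algorithm for a cluster, we partition it into cells, recurse on the cells, and merge the results with the help of a guide. We state the three components here and construct them in Sections 4–6.

### 3.1 Onion layerings

The first component is the analogue of an onion partition. Its third property is the cancellation between radius and separation probability.

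**Theorem 3.1 (Onion layerings).** *Every cluster has a layering, with depth $F_0$, whose cells partition $P$. Each cell $K$ has a radius $R_K$ determined by the heights. Write $R(v)$ for the radius of the cell containing $v$. The following hold.*

1. ***Small cells.** Always $\operatorname{diam}_d(K)\le R_K$ and $\sigma_m\le R_K\le\sigma_0$.*
2. ***Gentle slope.** Always $|F_0(u)-F_0(v)|\le2\rho(u,v)$.*
3. ***Rare separation.** For every family of priced moves with budget $\Phi$, and for any fixed heights in other layerings,*
$$\mathbb E\sum_tR(r_t)\,\mathbf 1[r_t,z_t\text{ lie in different cells}]\le9\Phi.$$

### 3.2 Guides

**Definition 3.2 (Guide).** Place as many *dummy servers* at each point of $P$ as there are requests in the instance. A *guide* answers each request $r_t$ located in $P$, online, with a previously unused server $z_t$ in $P$, real or dummy. Step $t$ is *crossing* if $r_t$ and $z_t$ lie in different cells. Let $\mathcal X$ be the set of crossing steps, and let $D$ be the number of dummy steps.

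A guide may move a great deal within a cell. We only need to control its crossing steps and its use of dummies.

**Theorem 3.3 (Stable guides).** *Every cluster has a randomized guide, depending on the onion layering, such that*
$$RD\le\Phi(P),\qquad \mathbb E\sum_{t\in\mathcal X}R(r_t)\le9\Phi(P),\qquad \mathbb E\sum_{t\in\mathcal X}d(r_t,z_t)\le O(\log n)\,\Phi(P).$$

### 3.3 Merging

The last component follows the guide between cells and the local algorithms within them. The local costs appear with coefficient one.

**Lemma 3.4 (Merge).** *Fix the cells, a guide, and a local algorithm for each cell, including all their random choices. Using fresh randomness, these can be merged into a local algorithm for $P$ of expected cost at most*
$$\sum_K\operatorname{cost}(K)+\sum_{t\in\mathcal X}d(r_t,z_t)+O(\log n)\Big(\sum_{t\in\mathcal X}R(r_t)+\sum_KR_K\,b(K)+RD\Big).$$

### Putting the components together

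> **Algorithm 1: Match$(P,R)$**
>
> 1. If $P$ is a single point, serve its requests there while a server remains, and return.
> 2. Sample an **onion layering** of $(P,R)$.
> 3. For each nonempty cell $K$, simulate Match$(K,R_K)$ on the requests located in $K$.
> 4. Simulate the **guide** on the requests located in $P$.
> 5. Serve requests according to the **merge** of these simulations.

The recursion has bounded depth, since $R$ shrinks by a factor of at least $A^m$ at each level. Every simulation receives a subsequence of the original requests, unaffected by any assignment decision.

*Proof of Theorem 1.1.* Run Match$(S,\operatorname{diam}S)$. Summing over all clusters in the recursion, put
$$\mathcal A=\mathbb E\sum_Pa(P),\qquad \mathcal B=\mathbb E\sum_PR_P\,b(P).$$
Theorem 3.3 and Lemma 3.4 bound the expected cost by $O(\log n)(\mathcal A+\mathcal B)$.

*Bounding $\mathcal B$.* Fix a cluster and $u,v\in P$. The triple
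$$\big(u,\ v,\ 2\rho(u,v)+F_0(u)-F_0(v)\big)$$
is a priced move for the onion layering, with budget $4\rho(u,v)$. Apply Theorem 3.1 to both orientations of each edge of $M^*$ inside $P$. Each edge leaving $P$ leaves exactly one cell, whose radius is at most $\sigma_0\le R/2$. Hence
$$\mathbb E\sum_KR_K\,b(K)\le72\,a(P)+\tfrac12R\,b(P).$$
Since $b(S)=0$, summing gives $\mathcal B\le72\mathcal A+\mathcal B/2$. Thus $\mathcal B\le144\mathcal A$.

*Bounding $\mathcal A$.* Fix an edge $(u,v)\in M^*$ of positive length. A cluster containing both ends has $R\ge d(u,v)$, and it has $\delta(u,v)=0$ if $R>n^3d(u,v)$. So the edge contributes to $a(P)$ for at most $1+\ln n/(mW)$ clusters.

Let $P_0\supseteq P_1\supseteq\cdots$ be the clusters containing $u$, with the final singleton repeated. The diameter of $P_{k+3}$ is at most $R_{P_k}A^{-3m}$. Therefore $P_{k+3}$ lies in the ball that defines $\Lambda(u)$ in $P_k$, and
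$$\Lambda(u)\le W+\ln\frac{|P_k|}{|P_{k+3}|}.$$
Over the contributing clusters these values sum to at most $W+(\ln n)/m+3\ln n\le5\ln n$. The same holds for $v$. It follows that $\mathcal A\le(10\ln n/W)\,\mathrm{OPT}$.

The competitive ratio is therefore $O((\log^2n)/W)=O((\log n\log\log n)^{3/2})$. ∎

## 4 Onion layerings

We begin with the consequence of (2) that drives the analysis.

**Lemma 4.1 (Exit lemma).** *Let $(r,z,g)$ be a priced move, and fix all heights except $\xi_c$. Let $\chi(x)$ indicate that $r\in K_c$ and $z\notin K_c$ when $\xi_c=x$. With integrals taken over the range of $\xi_c$, every $y$ in that range satisfies*
$$\int_{x\le y}\chi(x)\,dx\le g(y)\,\mathbf 1[r\in K_c\text{ when }\xi_c=y]. \tag{3}$$
*Consequently,*
$$\int\Pr[\xi_c\ge x]\,\chi(x)\,dx\le\mathbb E\big[g\,\mathbf 1[r\in K_c]\big]. \tag{4}$$

*Proof.* The cell $K_c$ grows with $\xi_c$. If $r\notin K_c$ at height $y$, both sides of (3) vanish. Otherwise, let $x_0$ be the infimum of the heights at which $r\in K_c$. Then $\chi=0$ below $x_0$, and $g'=\chi$ almost everywhere on $(x_0,y)$. The integral equals $g(y)-g(x_0)\le g(y)$. Taking the expectation over $y=\xi_c$ gives (4). ∎

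To obtain property 3 from (4), we choose heights whose tail probability, divided by their density, is essentially the radius of the cell.

#### Construction

The *class* of $v\in P$ is the least $i\in\{1,\dots,m\}$ such that
$$N(v,\sigma_i)\ge|P|\,e^{-2^iW}.$$
It exists because $2^mW\ge\ln n$. The anchors of class $i$ form a maximal set of class-$i$ points at pairwise $\delta$-distance greater than $2\sigma_i$. Their $\sigma_i$-balls are disjoint, so there are at most $e^{2^iW}$ of them.

For an anchor $c$ of class $i$, let $E_c$ be a standard exponential variable conditioned on $E_c\le2^{i+1}W$. Set
$$X_c=3\sigma_i\,e^{E_c/2^i},\qquad \xi_c=2^iX_c,\qquad \psi_c(v)=2^i\delta(v,c),\qquad R_{K_c}=3X_c.$$

*Proof of Theorem 3.1.* Every point is within $2\sigma_i$ of an anchor of its own class $i$. So all depths are positive, and the cells partition $P$.

*Small cells.* We have $K_c\subseteq B(c,X_c)$. By (1), its diameter is at most $2X_c+\sigma_m\le3X_c$. Since $e^W\ge9$,
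$$\sigma_m\le3X_c\le9e^{2W}\sigma_i\le\sigma_{i-1}\le\sigma_0. \tag{5}$$

*Gentle slope.* Let $u\in K_c$, where $c$ has class $i$. We claim that $\Lambda(u)\ge2^{i-1}W$. This is clear for $i=1$. For $i\ge2$, (5) gives $B(u,\sigma_m/4)\subseteq B(c,\sigma_{i-1})$. The latter ball has fewer than $|P|e^{-2^{i-1}W}$ points, by the minimality of the class of $c$. This proves the claim, and so
$$F_0(u)-F_0(v)\le\psi_c(v)-\psi_c(u)\le2^i\delta(u,v)\le2\rho(u,v).$$

*Rare separation.* Before conditioning, $\xi_c$ has tail function $T(x)=(x/x_{\min})^{-2^i}$, where $x_{\min}=3\cdot2^i\sigma_i$. Its density is $2^iT(x)/x$. Conditioning removes an upper tail of probability $\tau_c=e^{-2^{i+1}W}$. The resulting density $p$ satisfies
$$\frac{x}{2^i}\,p(x)=\frac{T(x)}{1-\tau_c}\le\Pr[\xi_c\ge x]+2\tau_c.$$
Multiply by $\chi$ and integrate. Use (4) for the first term, and (3) at the largest height $x_{\max}$ for the second. This gives
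$$\mathbb E\big[X_c\mathbf 1[r_t\in K_c,\ z_t\notin K_c]\big]\le\mathbb E\big[g_t\mathbf 1[r_t\in K_c]\big]+2\tau_c\,\mathbb E\big[g_t|_{\xi_c=x_{\max}}\big].$$

Now sum over $t$ and $c$. The budget holds for all heights, and $\sum_c\tau_c\le\sum_ie^{-2^iW}\le1$. The total is thus at most $3\Phi$. Since $R_{K_c}=3X_c$, property 3 follows. ∎

## 5 Guides

The onion layering bounds how often a guide crosses between cells. To bound how far it travels, we add layerings at all scales between $\sigma_m$ and $R$. The following lemma is proved in Appendix A.

**Lemma 5.1 (Damping).** *Every cluster has a finite family of independent layerings, with total depth $G$, and an event $\mathcal E$ determined by their heights, such that:*

1. *Always $|G(u)-G(v)|\le\rho(u,v)$.*
2. *The event $\mathcal E$ fails with probability at most $2\sigma_m/R$.*
3. *For every family of priced moves with budget $\Phi$,*
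$$\mathbb E\Big[\mathbf 1_{\mathcal E}\sum_t\delta(r_t,z_t)\,\mathbf 1[\delta(r_t,z_t)>4\sigma_m]\Big]\le O(\log n)\,\Phi.$$

*Proof of Theorem 3.3.* Sample these layerings independently of the onion layering, and put $F=F_0+G$. Give the assignment of a request $r$ to a server $s$ the cost
$$w(r,s)=3\rho(r,s)+F(r)-F(s)+R\cdot\mathbf 1[s\text{ is a dummy}].$$
Without its last term, this cost lies in $[0,6\rho(r,s)]$.

The guide maintains a minimum $w$-cost matching of the requests seen so far. It uses successive shortest augmenting paths, with a fixed rule for ties. Each augmentation adds one server to the set of used servers, and this server is $z_t$. Let $f_t$ be the optimal cost after $t$ requests, and put $g_t=f_t-f_{t-1}$.

*The moves are priced.* Costs are nonnegative, so $g_t\ge0$. Fix all heights except $\xi_c$. The cost of any fixed matching is piecewise linear in $\xi_c$. Its slope is the number of its requests in $K_c$ minus the number of its servers in $K_c$.

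The function $f_t$ is a minimum of finitely many such functions. Apart from finitely many values of $\xi_c$, every minimizer therefore has slope $f_t'$. Thus
$$f_t'=\sum_{k\le t}\big(\mathbf 1[r_k\in K_c]-\mathbf 1[z_k\in K_c]\big)$$
almost everywhere. Subtracting the formula for $t-1$ gives (2).

*The budget is $\Phi(P)$.* The sum $\sum_tg_t$ is the final optimal cost. One feasible matching uses the edges of $M^*$ inside $P$ and sends every other request to a dummy at its own location. It costs at most $6a(P)+R\,b(P)=\Phi(P)$, for all heights.

*The three bounds.* Each used dummy contributes at least $R$ to the final cost, so $RD\le\Phi(P)$. Theorem 3.1 gives the second bound.

For the third, consider a crossing step. By (1) and $R(r_t)\ge\sigma_m$,
$$d(r_t,z_t)\le\delta(r_t,z_t)\,\mathbf 1[\delta(r_t,z_t)>4\sigma_m]+5R(r_t).$$
So the contribution from the event $\mathcal E$ is $O(\log n)\Phi(P)$.

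When $\mathcal E$ fails, use $d(r_t,z_t)\le(R/\sigma_m)R(r_t)$. Theorem 3.1 holds for every fixed value of the damping heights. This contribution is therefore at most $(2\sigma_m/R)(R/\sigma_m)\cdot9\Phi(P)=18\Phi(P)$. ∎

## 6 Merging local algorithms

For multisets of equal size, let $\operatorname{EMD}$ denote the minimum $d$-cost of a perfect matching between them. The first lemma, which is standard, lets us rearrange the set of used servers provided that we pay for the movement.

**Lemma 6.1 (Lazy simulation).** *Suppose an online procedure maintains sets $Z_t$ of servers with $|Z_t|=t$. Then an online matching algorithm can serve the requests at cost at most $\sum_t\operatorname{EMD}(Z_{t-1}+r_t,Z_t)$, using only servers that appear in these sets.*

*Proof.* Let $Y_{t-1}$ be the set of servers actually used. By the triangle inequality, some optimal matching from $Y_{t-1}+r_t$ to $Z_t$ fixes every server of $Y_{t-1}\cap Z_t$. It sends $r_t$ to some $s\notin Y_{t-1}$. Assign $r_t$ to $s$. Then
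$$d(r_t,s)+\operatorname{EMD}(Y_t,Z_t)\le\operatorname{EMD}(Y_{t-1}+r_t,Z_t)\le\operatorname{EMD}(Y_{t-1},Z_{t-1})+\operatorname{EMD}(Z_{t-1}+r_t,Z_t).$$
Sum over $t$. ∎

Next we adjust a growing set $U\subseteq K$ to a prescribed size $y\le|K|$. Fix a uniformly random order on $K$, and define $\operatorname{Fill}(U,y)$ as follows. If $y\le|U|$, it consists of the $y$ newest elements of $U$. Otherwise, it consists of $U$ and the first $y-|U|$ elements of $K\setminus U$.

**Lemma 6.2 (Filling).** *Start with $U=\emptyset$ and $y=0$. Suppose that $|U|$ and $y$ each grow by at most one per step, and that the evolution of $(U,y)$ is independent of the random order. Let $Z=\operatorname{Fill}(U,y)$.*

1. *If only $y$ grows, $Z$ gains one element.*
2. *If only $U$ grows, $Z$ changes by at most one swap.*
3. *If both grow, $Z$ gains one element. This is the new element of $U$, unless that element was already in $Z$, in which case we say there is a* collision.

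*If $k\ge0$ and $y-|U|\le k$ throughout, the expected number of collisions is $O(k\log n)$.*

*Proof.* The three statements follow from the definition. A collision has probability at most $k/|K\setminus U|$, and the denominator decreases whenever $U$ grows. ∎

*Proof of Lemma 3.4.* For each cell $K$, let $U_K$ be the set of servers used so far by its local algorithm. Let $y_K$ count the real servers of $K$ used so far by the guide. Maintain
$$Z=\bigcup_K\operatorname{Fill}(U_K,y_K).$$
This set grows by one in each real step of the guide. Consider a request $r\in K$ that the guide answers with $z$. Lemma 6.2 bounds the cost of updating $Z$, including the insertion of $r$ in a real step, as follows.

| Step | Cost at most |
|---|---|
| $z\in K$ is real, and the local algorithm assigns $r$ to $x$ | $d(r,x)+R_K\mathbf 1[\text{collision}]$ |
| $z\in K$ is real, and the local algorithm ignores $r$ | $R_K$ |
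| $z\in K'\ne K$ is real | $R_K+d(r,z)+R_{K'}$ |
| $z$ is a dummy | $R_K$ |

Let $\mathrm{req}_K$ count the requests in $K$. Let $\mathrm{out}_K$ count those that fall in the last two rows. Let $\mathrm{in}_K$ count the steps of the third row whose server is in $K$. Then
$$\mathrm{req}_K-\mathrm{out}_K+\mathrm{in}_K\le|K|,\qquad \big|\mathrm{req}_K-|K|\big|\le b(K).$$
It follows that $\mathrm{in}_K\le\mathrm{out}_K+b(K)$, and that the second row occurs at most $b(K)$ times.

Moreover, $y_K-|U_K|\le\mathrm{in}_K$ throughout. Indeed, $|U_K|$ equals the number of requests seen in $K$ until it reaches $|K|$, and $y_K\le|K|$. By Lemma 6.2, the total expected cost is at most
$$\sum_K\operatorname{cost}(K)+\sum_{t\in\mathcal X}d(r_t,z_t)+O(\log n)\sum_KR_K\big(\mathrm{out}_K+b(K)\big).$$
Also, $\sum_KR_K\,\mathrm{out}_K\le\sum_{t\in\mathcal X}R(r_t)+RD$.

Apply Lemma 6.1 to the real steps, charging the swaps of each dummy step to the next real step. This gives an online algorithm that serves the requests of the real steps within the claimed bound. Let $U$ be its set of used servers.

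To serve the dummy steps as well, maintain $\operatorname{Fill}(U,t)$ on $P$ for $t\le|P|$, using a fresh random order. Each dummy step and each collision adds at most $R$ to the cost. Since $t-|U|\le D$, the expected increase is $O(RD\log n)$. A second application of Lemma 6.1 gives the required local algorithm. ∎

## 7 Application: online transportation

*Proof of Corollary 2.3.* Define clusters, ball sizes and layerings on the set of sites. In the guides, the local algorithms and Section 6, treat each unit of capacity as a separate server. The number of servers enters the bounds only through the collision estimate in Lemma 6.2. We restore that estimate by changing the random order.

Label the servers at each site $1,2,\dots$. They are interchangeable, so we may assume that $U$ takes the largest free label at a site. Order servers by increasing label, breaking ties by a uniformly random order on the sites.

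Suppose $U$ takes a server with label $i$ when exactly $x$ sites have that label free. At least $(i-1)x$ free servers have smaller labels. The probability of a collision is therefore at most
$$\frac{\min\{x,\ (k-(i-1)x)^+\}}{x}.$$
Each pair $(i,x)$ occurs at most once. Summing over $i$ gives $k/x$, and summing over $x\le n$ gives $O(k\log n)$. ∎

## 8 Open questions

- Is there an $O(\log n)$-competitive algorithm for general metrics?
- Our merge places a request that enters a cell at a random free server. Can information from finer scales reduce the resulting logarithmic loss?
- When there are only $k\ll n$ requests, can our bound be obtained with $k$ in place of $n$?

## Appendix A: Missing proof from Section 5

We prove Lemma 5.1. At each scale we use exponential heights, capped so that the cells stay small. The exit lemma gives no information about an anchor whose height equals its cap. We therefore use several layerings per scale, with increasing caps and decreasing weights.

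#### Construction

Let $J=\lceil\log_2(R/\sigma_m)\rceil$ and $\Delta_j=R2^{-j}$ for $0\le j\le J$. Thus $\sigma_m/2<\Delta_J\le\sigma_m$. Let $Q$ be the least integer with $2^Q\ge W+2J$. Then $J=O(mW)$ and $Q=O(m)$. Put
$$\kappa(v,x)=1+\frac1W\ln\frac{|P|}{N(v,x)},\qquad \omega=\frac1{Cm^2W},$$
where $C$ is a sufficiently large absolute constant. We have $1\le\kappa<2^{m+1}$, and $\kappa(v,x)\le\Lambda(v)/W$ for $x\ge\sigma_m/4$.

There is one layering for each pair $(j,q)$ with $0\le j\le J$ and $0\le q\le Q$. Every point of $P$ is an anchor in it. Writing $\Delta=\Delta_j$ and $\theta=\omega\Delta2^{-q}$, define
$$T_c=\ln N(c,8\Delta)+2^q\kappa(c,8\Delta),$$
$$\beta(v)=\frac2\Delta\int_{\Delta/2}^{\Delta}\ln N(v,x)\,dx-\ln(3\ln n),\qquad \varphi_c(v)=\min\Big\{1,\Big(\frac{\delta(v,c)}{\Delta}-1\Big)^+\Big\}.$$
With independent standard exponentials $E_c$, set
$$\xi_c=\theta\min\{E_c,T_c\},\qquad \psi_c(v)=\theta\big((1-\varphi_c(v))\beta(v)+\varphi_c(v)T_c\big).$$
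Then $K_c\subseteq B(c,2\Delta)$. Call $c$ *capped* if $E_c\ge T_c$. Abbreviating $\kappa=\kappa(c,8\Delta)$, we have
$$\Pr[c\text{ is capped}]=\frac{e^{-2^q\kappa}}{N(c,8\Delta)},\qquad \frac1{N(c,8\Delta)}\le\frac{e^{W\kappa}}{|P|}. \tag{6}$$

#### Property 1: the slope

Consider the layering $(j,q)$, with depth $F_{j,q}$, and two points $u,v$. Put
$$\gamma_j=\ln\frac{N(u,10\Delta)}{N(u,\Delta/2)},\qquad \Gamma=\gamma_j+\ln(3\ln n)+2^q\Lambda(u)/W.$$
We claim that
$$F_{j,q}(u)-F_{j,q}(v)\le3\theta\,\Gamma\,\delta(u,v)/\Delta. \tag{7}$$
This is clear if $F_{j,q}(u)=0$, so suppose $u\in K_c$. Then $B(u,6\Delta)\subseteq B(c,8\Delta)\subseteq B(u,10\Delta)$, which gives $0\le T_c-\beta(u)\le\Gamma$. In particular $F_{j,q}(u)\le\theta\Gamma$, and (7) follows if $\delta(u,v)>\Delta$.

If $\delta(u,v)\le\Delta$, the inequality $N(v,x)\le N(u,x+\delta(u,v))$ gives
$$\beta(v)-\beta(u)\le\frac2\Delta\int_0^{\delta(u,v)}\ln\frac{N(u,\Delta+y)}{N(u,\Delta/2+y)}\,dy\le\frac{2\gamma_j\,\delta(u,v)}{\Delta}.$$
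The left side of (7) is at most
$$\psi_c(v)-\psi_c(u)=\theta\Big[(1-\varphi_c(v))\big(\beta(v)-\beta(u)\big)+\big(\varphi_c(v)-\varphi_c(u)\big)\big(T_c-\beta(u)\big)\Big].$$
Since $\varphi_c$ is $1/\Delta$-Lipschitz, (7) follows.

Telescoping over the residue classes of $j$ modulo $5$ gives $\sum_j\gamma_j\le5\Lambda(u)$. Summing (7) over $j$ and $q$ yields
$$G(u)-G(v)\le3\omega\,\delta(u,v)\Big[10\Lambda(u)+2(J+1)\ln(3\ln n)+(J+1)(Q+1)\frac{\Lambda(u)}W\Big].$$
The bracket is $O(m^2\Lambda(u))$, because $\Lambda(u)\ge W$. For large $C$, the right side is at most $\rho(u,v)$. Exchanging $u$ and $v$ proves property 1.

#### Property 2: the good event

Let $\mathcal E$ be the event that every point has positive depth in every layering, and that no anchor is capped in any layering $(j,Q)$.

If $v$ has depth zero in layering $(j,q)$, then every $c\in B(v,\Delta)$ satisfies
$$E_c\le\beta(v)\le\ln\frac{N(v,\Delta)}{3\ln n}.$$
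This is impossible if the right side is negative. Otherwise it has probability at most $(1-3\ln n/N(v,\Delta))^{N(v,\Delta)}\le n^{-3}$. There are at most $n$ points and at most $n$ layerings. So some depth vanishes with probability at most $1/n\le\sigma_m/R$.

By (6), some anchor is capped in a layering $(j,Q)$ with probability at most
$$(J+1)\,e^{-(2^Q-W)}\le(J+1)\,e^{-2J}\le2^{-J}\le\sigma_m/R.$$
This proves property 2.

#### Property 3: the distance travelled

Let $q_j(v)$ be the least $q$ such that no anchor in $B(v,2\Delta_j)$ is capped in layering $(j,q)$. If there is no such $q$, let $q_j(v)=Q$. Put
$$Y=\max_{v\in P}\sum_{j=0}^J2^{q_j(v)}.$$

**Claim A.1.** $\mathbb E\,Y=O(mW)$.

*Proof.* The *type* of a pair $(c,j)$ is $\lfloor\log_2\kappa(c,8\Delta_j)\rfloor\in\{0,\dots,m\}$. A *chain of type $i$* is a possibly empty list $(c_l,j_l,q_l)_{l\le k}$ such that:

- $j_1<\dots<j_k$;
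- every $(c_l,j_l)$ has type $i$;
- $\delta(c_l,c_k)\le4\Delta_{j_l}$ for every $l$.

Its weight is $\sum_l2^{q_l}$. It is *present* if each $c_l$ is capped in layering $(j_l,q_l)$. Let $Y_i$ be the largest weight of a present chain of type $i$.

Fix $v$. Whenever $q_j(v)\ge1$, some anchor of $B(v,2\Delta_j)$ is capped in layering $(j,q_j(v)-1)$. Grouping these anchors by type produces present chains. Hence
$$Y\le J+1+2\sum_iY_i.$$

Fix $i$ and a nonempty list of indices $(j_l,q_l)$. We sum the probability of being present over the choices of anchors, using (6) and the independence of the layerings. For the last anchor,
$$\sum_{c_k}\frac1{N(c_k,8\Delta_{j_k})}\le e^{2^{i+1}W}.$$
For $l<k$, the sum of $1/N(c_l,8\Delta_{j_l})$ over $c_l\in B(c_k,4\Delta_{j_l})$ is at most $1$, since each denominator is at least the size of that ball. The expected number of present chains with these indices is therefore at most
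$$e^{2^{i+1}W}\prod_le^{-2^{q_l+i}}.$$

Summing over all lists of indices, including the empty one, gives
$$\mathbb E\,e^{2^{i-1}Y_i}\le e^{2^{i+1}W}\Big(1+\sum_{q\ge0}e^{-2^{q+i-1}}\Big)^{J+1}\le e^{2^{i+1}W+J+1}.$$
By Jensen's inequality, $\mathbb E\,Y_i\le4W+2^{1-i}(J+1)$. Sum over $0\le i\le m$. ∎

Now let $(r,z,g)$ be a priced move. Below its cap, a height in layering $(j,q)$ has density $\Pr[\xi_c\ge x]/\theta$. So for any fixed values of the other heights, (4) gives
$$\omega\Delta_j2^{-q}\,\Pr[c\text{ is not capped},\ r\in K_c,\ z\notin K_c]\le\mathbb E\big[g\,\mathbf 1[r\in K_c]\big]. \tag{8}$$

On $\mathcal E$, the point $r$ lies in the cell of an uncapped anchor in layering $(j,q_j(r))$. If $\delta(r,z)>4\Delta_j$, then $z$ lies outside that cell. The event $q_j(r)\ge q$ depends only on the layerings $(j,q')$ with $q'<q$. We may therefore multiply (8) by $2^q\mathbf 1[q_j(r)\ge q]$, take expectations, and sum over $c$ and $q$. This gives
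$$\omega\Delta_j\Pr[\mathcal E,\ \delta(r,z)>4\Delta_j]\le2\,\mathbb E\big[g\,2^{q_j(r)}\big].$$

Every $x\in[0,R]$ satisfies $x\,\mathbf 1[x>4\sigma_m]\le8\sum_j\Delta_j\mathbf 1[x>4\Delta_j]$. For a family with budget $\Phi$, the expectation in property 3 is thus at most
$$\frac{16}{\omega}\,\mathbb E\Big[Y\sum_tg_t\Big]\le\frac{16\,\Phi}{\omega}\,\mathbb E\,Y=O(m^3W^2)\,\Phi=O(\log n)\,\Phi.$$
This completes the proof of Lemma 5.1. ∎
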